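# The canonical bundle formula beyond rank one, and the necessity of the ample perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fujino proved that if $(X,\Delta)$ is sub-klt, $K_X+\Delta\sim_{\mathbb Q}f^*A$ and $f_*\mathcal O_X(\lceil-\Delta\rceil)=\mathcal O_S$, then $A+\epsilon H\sim_{\mathbb Q}K_S+B$ for a klt pair $(S,B)$. We show that it suffices that $\mathcal O_S$ be a direct summand of this sheaf, and we prove a log canonical version. It follows that $\mathbb Q$-Gorenstein pure subrings of log canonical rings are log canonical. In Fujino's setting we show that the moduli divisor is abundant, so that $\epsilon H$ can be removed, as soon as some multiple of it has a section. Finally we construct a threefold for which $\epsilon H$ cannot be removed. This disproves the b-semiampleness conjecture for sub-pairs.

## 1. Introduction

We work over $\mathbb C$. A *sub-pair* $(X,\Delta)$ is a normal variety with a $\mathbb Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\mathbb Q$-Cartier. We write $\Delta=\Delta^+-\Delta^-$ for its positive and negative parts. The words *klt* and *lc*, without "sub", include $\Delta\ge0$.

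Let $f\colon X\to S$ be a proper surjective morphism with connected fibres onto a normal projective variety. Let $(X,\Delta)$ be sub-klt with $K_X+\Delta\sim_{\mathbb Q}f^*A$, where $A$ is $\mathbb Q$-Cartier. The main theorem of [Fu99] says that if
$$f_*\mathcal O_X(\lceil-\Delta\rceil)=\mathcal O_S,\tag{F}$$
then for every ample $H$ and rational $\epsilon>0$ there is a klt pair $(S,B)$ with $K_S+B\sim_{\mathbb Q}A+\epsilon H$.

That theorem also has a version with $(S,B)$ only sub-klt. This version needs no hypothesis and no $\epsilon$: subtract from $A-K_S$ a large multiple of an ample divisor containing $\operatorname{Sing}S\cup\operatorname{Supp}(A-K_S)$, and add back a general $\mathbb Q$-linearly equivalent divisor. So the content lies in $B\geq0$.

### Previously known results

* **$\Delta$ effective on the generic fibre.** Ambro [Am05] proved that the moduli divisor is nef and abundant, and so removed $\epsilon H$. Fujino and Gongyo treated generically finite morphisms with $\Delta\ge0$ [FG12], and lc fibres [FG14]. Bakker, Filipazzi, Mauri and Tsimerman [BFMT] proved that the moduli divisor is b-semiample, also for lc fibres. Hu, Liu and Shen [HLS] gave a second proof.
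* **General $\Delta$.** Under the condition that the sheaf in (F), or its lc analogue, has rank one, the moduli divisor is b-nef [Am04, FG14, Fu22]. It is b-semiample if the base is a curve or if it is numerically trivial [Am04, Am05, FFL]. Fujino conjectured that it is always b-semiample [Fu22, Conjecture 1.4]. This would remove $\epsilon H$ from his theorem.

### New results

We use generalized pairs [BZ] in the following form. Let $S$ be normal and quasi-projective, and let $A$ be a $\mathbb Q$-Cartier $\mathbb Q$-divisor. A *generalized lc structure* on $(S,A)$ consists of:

* a normal projective variety $T_1$ with a nef $\mathbb Q$-Cartier $\mathbb Q$-divisor $M_1$;
* a proper birational morphism $\rho_1\colon T_1^\circ\to S$ from an open subset of $T_1$;
* a sub-lc sub-pair $(T_1^\circ,B_1)$ with $K_{T_1^\circ}+B_1+M_1\sim_{\mathbb Q}\rho_1^*A$ and $\rho_{1*}B_1\ge0$.

It is *generalized klt* if $(T_1^\circ,B_1)$ is sub-klt.

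**Theorem A.** *Let $f\colon X\to S$ be a proper surjective morphism of normal varieties, with $S$ quasi-projective. Let $(X,\Delta)$ be sub-lc with $K_X+\Delta\sim_{\mathbb Q}f^*A$. Assume that the inclusion*
$$\mathcal O_S\longrightarrow f_*\mathcal O_X(\lceil\Delta^-\rceil)$$
*splits as a map of $\mathcal O_S$-modules. Then:*

1. *$(S,A)$ has a generalized lc structure. If $K_S$ is $\mathbb Q$-Cartier, then $S$ is lc.*
2. *Suppose every lc centre of $(X,\Delta)$ dominates $S$, for example that $(X,\Delta)$ is sub-klt. Then the structure is generalized klt, and for every ample $H$ and rational $\epsilon>0$ there is a klt pair $(S,B)$ with $K_S+B\sim_{\mathbb Q}A+\epsilon H$.*

In the sub-klt case $\lceil\Delta^-\rceil=\lceil-\Delta\rceil$, so this contains Fujino's theorem. The direct image may now have any rank, and the fibres need not be connected.

Dropping the rank condition lets us treat affine morphisms. A normal variety $Y$ is *of lc type* (*of klt type*) if $(Y,\Delta_Y)$ is lc (klt) for some $\Delta_Y$.

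**Corollary A′.** *Let $R\subset R'$ be a pure extension of finitely generated $\mathbb C$-domains, for example the inclusion of the invariants of a reductive group. If $\operatorname{Spec}R'$ is of lc type, then $(\operatorname{Spec}R,0)$ has a generalized lc structure. If moreover $R$ is $\mathbb Q$-Gorenstein, then $\operatorname{Spec}R$ is lc.*

For finitely generated algebras this answers a question of Schoutens [Sc], and the $\mathbb Q$-Gorenstein case of questions in [Zh] and [BGLM]. It was known for $K_R$ Cartier [GM], under further hypotheses on the non-klt locus [TY], and for $\mathbb Q$-Gorenstein rings assuming the weak ordinarity conjecture [Ya]. The proof also recovers Zhuang's theorem [Zh] that klt type descends. We do not prove that $\operatorname{Spec}R$ is of lc type when $R$ is not $\mathbb Q$-Gorenstein.

The next two theorems concern the term $\epsilon H$. The *moduli divisor* $M$ is the nef divisor of Kawamata's positivity theorem, taken on a sufficiently high smooth projective model of $S$ [Am04]. We write $\kappa$ and $\nu$ for Iitaka and numerical dimension.

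**Theorem B.** *Let $f\colon X\to S$ be proper and surjective with connected fibres, with $S$ normal and projective. Let $(X,\Delta)$ be sub-klt with $K_X+\Delta\sim_{\mathbb Q}f^*A$, and assume that $f_*\mathcal O_X(\lceil-\Delta\rceil)$ has rank one. Then*
$$\kappa(M)=-\infty\qquad\text{or}\qquad\kappa(M)=\nu(M).$$
*If $\kappa(M)\ge0$ and (F) holds, there is a klt pair $(S,B)$ with $K_X+\Delta\sim_{\mathbb Q}f^*(K_S+B)$.*

**Theorem C.** *There are a projective sub-klt threefold $(X,\Delta)$ and a surjective morphism $f\colon X\to S$ with connected fibres onto a smooth projective surface, such that (F) holds, $K_X+\Delta\sim_{\mathbb Q}f^*A$, and*
$$\kappa(S,A-K_S)=-\infty .$$
*Thus Fujino's theorem and Theorem A(2) are false for $\epsilon=0$. Moreover $\kappa(M)=-\infty$, so [Fu22, Conjecture 1.4] is false. Such examples exist in all dimensions $\dim X>\dim S\ge2$.*

This range of dimensions is optimal, since $M$ is semiample when $\dim S\le1$ [Am04, Theorem 0.1] or when $f$ is birational. In the example $\Delta$ is not effective on the generic fibre, so there is no conflict with [BFMT].

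## 2. Proof of Theorem A

The covering constructions below are those of Kawamata and Ambro (see [Am04]). The new point is the choice of nef divisor. The usual moduli divisor is a subsheaf of a nef Hodge bundle, which gives no positivity in higher rank. We use instead the *quotient* of that bundle defined by the splitting.

We need the following result.

**Semipositivity theorem** [FF14, Theorem 1.1]. *Let $p\colon W\to T$ be a morphism of smooth projective varieties, and let $\Gamma\subset W$ and $\Sigma\subset T$ be reduced simple normal crossing (snc) divisors. Suppose every stratum of $(W,\Gamma)$, including $W$, dominates $T$ and is smooth over $T\setminus\Sigma$. Suppose the local systems $R^i(p|_{W\setminus\Gamma})_!\mathbb Q$ on $T\setminus\Sigma$ have unipotent local monodromy. Then $p_*\omega_{W/T}(\Gamma)$ is locally free and nef.*

We apply it componentwise when $W$ is disconnected.

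For a divisorial valuation $v=c\cdot\operatorname{ord}_F$ of a function field and a rational top form $\xi$, put
$$a_v(\xi)=c\,(1+\operatorname{ord}_F\xi).$$
Then $a_v(u\xi)=v(u)+a_v(\xi)$. By the Hurwitz formula, $a_v(\xi)$ is unchanged when we pass to a finite extension and extend $v$. A valuation of a finite product of fields means a valuation of one factor.

### Step 1. Models

Put $K=\mathbb C(S)$ and $L=\mathbb C(X)$. Fix a rational top form $\alpha\neq0$ on $S$, and use $\operatorname{div}\alpha$ as the canonical divisor on every model of $S$.

For some $r\ge1$ there is a rational $r$-canonical form $\psi\sigma_0^{\otimes r}$ on $X$ with divisor $r(f^*A-\Delta)$. Here $\psi\in L$ and $\sigma_0$ is a rational top form. Put
$$\widetilde L=L[z]/(z^r-\psi),\qquad \sigma=z\sigma_0 .$$
The group $\mu_r$ acts on $\widetilde L$ with invariants $L$.

Let $v$ be a divisorial valuation of a finite extension of $\widetilde L$ which has a centre on $X$. Write $a(v)$ for the log discrepancy of $v|_L$ with respect to $(X,\Delta)$. Then
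$$a(v)=a_v(\sigma)-v(f^*A)\ \ge 0.\tag{1}$$

By Chow's lemma, equivariant resolution and generic smoothness, we can choose a morphism $p\colon W\to T$ of smooth projective models of $\widetilde L$ and $K$, and an snc divisor $\Sigma\subset T$, with the following properties. (The model $W$ may be disconnected.)

* An open set $T^\circ\subset T$ has a proper birational morphism $\rho\colon T^\circ\to S$, and $W^\circ=p^{-1}(T^\circ)\to X$ is a proper morphism.
* $U=T\setminus\Sigma$ lies in $T^\circ$ and misses the supports of $\operatorname{div}\alpha$ and $\rho^*A$.
* $\operatorname{Supp}(\operatorname{div}\sigma)\cup p^{-1}(\Sigma)$ is snc.
* Over $U$, the group $\mu_r$ acts on $W$, and all strata of $(W,\operatorname{Supp}\operatorname{div}\sigma)$ are smooth over $U$.

Call a divisor *horizontal* if it dominates the base. Let $\Gamma$ be the sum of the horizontal prime divisors $F\subset W$ with $a(F)=0$. By (1), these are exactly the horizontal poles of $\sigma$, and the poles are simple.

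Let $P\subset T^\circ$ be a prime divisor with local equation $t$. Let $m_F$ be the multiplicity in $p^*P$ of a component $F$ dominating $P$, and put
$$\gamma_P=\min_F a(F)/m_F\ge0 .$$
By the snc conditions,
$$a(v)\ge\gamma_P\,v(t)\quad\text{whenever the centre of $v$ on $T$ is $P$},\tag{2}$$
and $\gamma_P=1$ if $P\not\subset\Sigma$. On $T^\circ$ define
$$\Theta=\sum_P(1-\gamma_P)P,\qquad \rho^*A-K_T=\sum_P\lambda_PP,\qquad N=\rho^*A-K_T-\Theta .$$
These divisors are supported on $\Sigma$. The divisor $\Theta$ is the usual discriminant. The sub-pair $(T^\circ,\Theta)$ is sub-lc, and it is sub-klt if all lc centres of $(X,\Delta)$ dominate $S$.

### Step 2. A nef bundle and its local description

Kawamata's covering theorem [KMM, Theorem 1-1-1] gives a finite Galois cover $\tau\colon T'\to T$ such that $T'$ is smooth, $\tau^{-1}\Sigma$ is snc, and the ramification indices over $\Sigma$ are divisible by any prescribed integer. We choose that integer so that:

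* it is divisible by all multiplicities in $p^*\Sigma$;
* $\tau^*N$ is integral;
* the quasi-unipotent local monodromies of the $R^i(p|_{W\setminus\Gamma})_!\mathbb Q$ become unipotent.

Let $G$ be the Galois group, $K'=\mathbb C(T')$, and $L'=\widetilde L\otimes_KK'$.

Compactify the base change of $(W,\Gamma)$ to $\tau^{-1}U$ to a morphism $p'\colon(W',\Gamma')\to T'$. We take $W'$ smooth and projective, $\Gamma'$ horizontal, and $\Gamma'\cup p'^{-1}\tau^{-1}\Sigma$ snc. Then every stratum of $(W',\Gamma')$ dominates $T'$. Hence
$$\mathcal E=p'_*\omega_{W'/T'}(\Gamma')$$
is locally free and nef.

Identify a function $u$ with the relative form $u\sigma/\alpha$. The generic fibre of $p_*\omega_{W/T}(\Gamma)$ becomes a $K$-subspace $E\subset\widetilde L$ containing $1$. It consists of the $u$ such that, for each horizontal prime divisor $F\subset W$,
$$\operatorname{ord}_Fu+a(F)>0\ \text{ if }a(F)>0,\qquad \operatorname{ord}_Fu\ge0\ \text{ if }a(F)=0.\tag{3}$$
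The generic fibre of $\mathcal E$ is $E\otimes_KK'\subset L'$.

**Lemma 2.1.** *Let $P'\subset T'$ be a prime divisor and $u\in E\otimes_KK'$. For a divisorial valuation $v$ of $L'$ with $v|_{K'}=\operatorname{ord}_{P'}$, put*
$$\ell_v(u)=v(u)+a_v(\sigma)-a_{P'}(\alpha).$$

1. *$u$ lies in the stalk $\mathcal E_{P'}$ if and only if $\ell_v(u)>-1$ for all such $v$.*
2. *If $u\in\mathcal E_{P'}$ and the centre of $v$ on $W$ is a divisor, then $\ell_v(u)\ge0$.*

*Proof.* (1) Let $t'$ be a local equation of $P'$ and $k=a_{P'}(\alpha)-1$. Then $t'^{-k}\alpha$ generates $\omega_{T'}$ at $P'$. So $u\in\mathcal E_{P'}$ means that $\xi=ut'^{-k}\sigma$ is a section of $\omega_{W'}(\Gamma')$ over the generic point of $P'$. Also $a_v(\xi)=\ell_v(u)+1$.

If $\xi$ is such a section, then $a_v(\xi)$ is at least the log discrepancy of $v$ for $(W',\Gamma')$. This is positive, because all strata are horizontal. Conversely, positivity of $a_v(\xi)$ for the components of $p'^*P'$ dominating $P'$ says that $\xi$ is regular along them.

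(2) Let $F\subset W$ be the centre, $P=\tau(P')$, and $e$ the ramification index of $P'$ over $P$. Then $m_F$ divides $e$: this holds by construction if $P\subset\Sigma$, and otherwise $m_F=1$. By Abhyankar's lemma, $v$ has ramification index one over $\operatorname{ord}_{P'}$, so its value group is $\mathbb Z$. Hence $\ell_v(u)\in\mathbb Z\cup\{\infty\}$, and (1) gives the claim. ∎

Since $\mathcal E$ is locally free, part (1) shows that it is stable under the action of $G$ on $E\otimes_KK'$. If $P=\tau(P')$ meets $T^\circ$, then equation (1) and $a_{P'}(\alpha)=e\,a_P(\alpha)$ give
$$\ell_v(u)=v(u)+a(v)+e(\lambda_P-1).\tag{4}$$
By (2) we have $a(v)\ge e\gamma_P$. The coefficient of $P'$ in $\tau^*N$ is $e(\lambda_P-1+\gamma_P)$. So Lemma 2.1(1) gives
$$\mathcal O_{T'}(\tau^*N)\cdot1\subset\mathcal E\quad\text{over }T^\circ.\tag{5}$$

### Step 3. The quotient defined by the splitting

Put $\mathcal F=f_*\mathcal O_X(\lceil\Delta^-\rceil)$, with generic fibre $V\subset L$. Let $\varphi\colon\mathcal F\to\mathcal O_S$ be a splitting, so that $\varphi(1)=1$. We use the following observation twice.

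$(*)$ *Let $F\subset X$ be a prime divisor and $u\in L$. If $\operatorname{ord}_Fu+a(F)>0$, then $u$ is a section of $\mathcal O_X(\lceil\Delta^-\rceil)$ at the generic point of $F$.*

Indeed, if $\delta$ is the coefficient of $F$ in $\Delta$, the integer $\operatorname{ord}_Fu$ exceeds $\delta-1$. So it is at least $\lfloor\delta\rfloor$.

Let $\operatorname{tr}\colon\widetilde L\to L$ be the average over $\mu_r$. For a prime divisor $F\subset X$, every extension of $\operatorname{ord}_F$ to $\widetilde L$ has a divisor as its centre on $W$, and $\mu_r$ permutes these extensions. So for $u\in E$, the function $\operatorname{tr}u$ satisfies (3) along every horizontal prime divisor of $X$. By $(*)$, $\operatorname{tr}(E)\subset V$.

Let $\Phi\colon E\otimes_KK'\to K'$ be the $K'$-linear extension of $\varphi\circ\operatorname{tr}$. It is $G$-equivariant and $\Phi(1)=1$. Thus
$$\mathfrak a=\Phi(\mathcal E)\subset K'$$
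is a nonzero $G$-invariant coherent fractional ideal on $T'$.

Let $T''$ be its normalized blow-up, and write $\mathfrak a\mathcal O_{T''}=\mathcal O_{T''}(M'')$. This line bundle is a quotient of the pull-back of $\mathcal E$, so $M''$ is nef. Put $T_1=T''/G$, with its birational morphism $\pi_1\colon T_1\to T$. The invariant Cartier divisor $M''$ is the pull-back of a nef $\mathbb Q$-Cartier $\mathbb Q$-divisor $M_1$ on $T_1$.

On $T_1^\circ=\pi_1^{-1}T^\circ$, put
$$\rho_1=\rho\pi_1,\qquad B_1=\rho_1^*A-K_{T_1}-M_1 .$$
Applying $\Phi$ to (5) gives $\mathcal O_{T'}(\tau^*N)\subset\mathfrak a$ over $T^\circ$. Hence $M_1\ge\pi_1^*N$ on $T_1^\circ$, that is,
$$K_{T_1}+B_1\le\pi_1^*(K_T+\Theta).$$
So $(T_1^\circ,B_1)$ is sub-lc, and it is sub-klt under the hypothesis of Theorem A(2).

### Step 4. Effectivity

Let $P\subset S$ be a prime divisor with local equation $t$. We identify $P$ with its strict transforms. Let $m$ be its coefficient in $M_1$, so that $b=\lambda_P-m$ is its coefficient in $B_1$. Suppose that $b<0$.

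The integral closure $\mathcal O'$ of $\mathcal O_{S,P}$ in $K'$ is a semilocal principal ideal domain. Choose $u\in\mathcal E\otimes\mathcal O'$ such that $c=\Phi(u)$ generates $\mathfrak a\mathcal O'$. Then $\operatorname{ord}_{P'}c=-em$ for every $P'$ over $P$. Put $u'=u/c$, so that $\Phi(u')=1$.

Let $F\subset X$ be a prime divisor with $f(F)=P$. Let $v$ be any extension of $\operatorname{ord}_F$ to $L'$, rescaled so that $v|_{K'}=\operatorname{ord}_{P'}$ for some $P'$ over $P$. Its centre on $W$ is a divisor. So Lemma 2.1(2) and (4) give
$$v(u')+a(v)\ \ge\ em-e(\lambda_P-1)=(1-b)\,v(t)>v(t).$$

Let $u''$ be the average of $u'$ over $\mu_r\times G$. Then $u''\in V$ and $\varphi(u'')=1$. The group permutes the extensions of $\operatorname{ord}_F$, so
$$\operatorname{ord}_F(u''/t)+a(F)>0$$
for every $F$ with $f(F)=P$. By $(*)$, $u''/t$ lies in the stalk $\mathcal F_P$. Then $1/t=\varphi(u''/t)\in\mathcal O_{S,P}$, a contradiction.

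Hence $\rho_{1*}B_1\ge0$, and we have the required generalized structure.

### Step 5. The remaining assertions

Suppose $K_S$ is $\mathbb Q$-Cartier, and put $D=\rho_1^*(A-K_S)-M_1$. Then $-D$ is $\rho_1$-nef and $\rho_{1*}D=\rho_{1*}B_1\ge0$. By the negativity lemma, $D\ge0$. Since $K_{T_1}+B_1=\rho_1^*K_S+D$, the variety $S$ is lc. This proves Theorem A(1).

For part (2) we use the usual perturbation argument.

**Lemma 2.2.** *Take a generalized klt structure on $(S,A)$, and a $\mathbb Q$-Cartier $\mathbb Q$-divisor $H'$ on a projective compactification $\overline S$ of $S$. Let $T_2$ be a smooth projective model dominating $T_1$ and $\overline S$. Suppose that on $T_2$ the pull-backs satisfy $M_1+H'\sim_{\mathbb Q}q^*C$, where $q\colon T_2\to Q$ is a surjection onto a smooth projective variety and $C$ is nef and big. Then there is a klt pair $(S,B)$ with $K_S+B\sim_{\mathbb Q}A+H'|_S$.*

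*Proof.* Let $(T_2^\circ,B_2)$ be the crepant pull-back of $(T_1^\circ,B_1)$. By Kodaira's lemma there is $C_0\ge0$ such that $C-C_0/j$ is ample for all $j\gg0$. Let $D$ be the sum of $q^*C_0/j$ and a general effective divisor $\mathbb Q$-linearly equivalent to the semiample divisor $q^*(C-C_0/j)$. For $j\gg0$, the sub-pair $(T_2^\circ,B_2+D)$ is sub-klt. Its log canonical divisor is $\mathbb Q$-linearly equivalent to the pull-back of $A+H'$. Take for $B$ the push-forward of $B_2+D$, which is effective. ∎

Choose $\overline S$ so that $\epsilon H$ extends, up to $\mathbb Q$-linear equivalence, to an ample $H'$. Then $M_1+H'$ is nef and big on $T_2$, and the lemma applies with $q=\mathrm{id}$. This proves Theorem A. ∎

## 3. Proof of Corollary A′

Put $Y=\operatorname{Spec}R'$ and $S=\operatorname{Spec}R$, and let $(Y,\Delta_Y)$ be lc. Purity gives $R=R'\cap\operatorname{Frac}R$, so $S$ is normal. Choose $m$ with $m(K_Y+\Delta_Y)$ Cartier, and rational functions $s_1,\dots,s_l$ generating $\mathcal O_Y(-m(K_Y+\Delta_Y))$.

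Embed $Y$ as a closed subvariety of $\mathbb A^k_S$. Let $X$ be a projective resolution of its closure in $\mathbb P^k_S$ on which the $s_i$ generate an invertible fractional ideal. Write this ideal as $\mathcal O_X(-m(K_X+\Delta_0))$. Over $Y$, the divisor $K_X+\Delta_0$ is the pull-back of $K_Y+\Delta_Y$. Let $H_\infty$ be the pull-back of the hyperplane at infinity. We may assume that $\operatorname{Supp}\Delta_0\cup\operatorname{Supp}H_\infty$ is snc.

For $j\gg0$, the sub-pair $(X,\Delta_0-jH_\infty)$ is sub-lc. The divisor $-(K_X+\Delta_0)+jH_\infty$ is a sum of semiample divisors. Let $D$ be a general effective divisor $\mathbb Q$-linearly equivalent to it, and put
$$\Delta=\Delta_0-jH_\infty+D.$$
Then $(X,\Delta)$ is sub-lc and $K_X+\Delta\sim_{\mathbb Q}0$.

Every component of $\Delta^-$ lies at infinity or is exceptional over $Y$. Therefore
$$R\subset H^0\bigl(X,\mathcal O_X(\lceil\Delta^-\rceil)\bigr)\subset R'.$$
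The first inclusion is pure because the composite is pure. Its cokernel is a finite $R$-module, because $X\to S$ is proper. A pure inclusion with finitely presented cokernel splits. So Theorem A applies with $A=0$. ∎

If $(Y,\Delta_Y)$ is klt, then $(X,\Delta)$ can be taken sub-klt, and Theorem A(2) shows that $S$ is of klt type.

## 4. Proof of Theorem B

### A statement about Hodge bundles

Let $T$ be smooth and projective of dimension $d$, and let $U\subset T$ be the complement of an snc divisor. Let $\mathbb V$ be a polarized integral variation of Hodge structure on $U$, of types $(k,0),\dots,(0,k)$, with unipotent local monodromy. Let a finite cyclic group act on it, and let $\mathbb W\subset\mathbb V_{\mathbb C}$ be an eigenspace such that $\mathbb W^{k,0}$ has rank one.

Let $\mathcal L$ be the canonical extension of $\mathbb W^{k,0}$ to $T$. Let $\theta$ be the Chern form of its Hodge metric on $U$. We use four known results.

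**(H1)** The form $\theta$ is semipositive, with kernel $\{\xi:\nabla_\xi\mathcal L\subset\mathcal L\}$ (Griffiths). The metric extends to a singular metric on $\mathcal L$ with plurisubharmonic weights, and $\mathcal L$ is nef [FF19]. For every subvariety $Z$ meeting $U$,
$$\mathcal L^{\dim Z}\cdot Z=\int_{Z\cap U}\theta^{\dim Z}$$
([CKS, §5], [Ko, §5]).

**(H2)** If $\Xi$ is a closed positive current in the class of a $\mathbb Q$-divisor $D$, its absolutely continuous part satisfies $\int_T\Xi_{\rm ac}^d\le\operatorname{vol}(D)$ [Bou, Theorem 1.2].

**(H3)** For a smooth variety $Z\to U$, the identity component of the Zariski closure of the monodromy of $\mathbb V|_Z$ is semisimple. Its Lie algebra is a Hodge substructure of $\operatorname{End}\mathbb V_z$ for every $z\in Z$ ([De, §4.2], [An]).

**(H4)** (Ax–Schanuel theorem, [BCFN, Theorem A].) Let $\mathbf G$ be a connected semisimple group. Let $\mathcal P\to Z$ be an algebraic principal $\mathbf G$-bundle with a flat connection whose horizontal leaves are Zariski dense. Let $\widehat\Lambda$ be an irreducible analytic germ in a horizontal leaf whose projection is Zariski dense in $Z$. Then the Zariski closure of $\widehat\Lambda$ has dimension at least $\dim\widehat\Lambda+\dim\mathbf G$.

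Let $\nu$ be the maximal rank of $\theta$. By (H1), on a dense Zariski open set $\mathcal K=\ker\theta$ is an algebraic foliation of codimension $\nu$. Its leaves are locally the fibres of the map $z\mapsto\mathcal L_z\in\mathbb P(\mathbb W_{z_0})$ given by parallel transport.

**Proposition 4.1.** *If $\kappa(\mathcal L)\ge0$, then on a dense Zariski open set all leaves of $\mathcal K$ are algebraic, and $\kappa(\mathcal L)=\nu(\mathcal L)=\nu$.*

*Proof.* Applying (H1) to general complete intersections gives $\nu(\mathcal L)=\nu$. If $\nu=d$, then $\mathcal L$ is big and the leaves are points. So assume $\nu<d$.

Take $0\ne s\in H^0(T,\mathcal L^m)$. Let $U_0\subset U$ be the Zariski open set where $s\ne0$ and $\theta$ has rank $\nu$.

*Step 1: $s$ is flat along $\mathcal K$.* In a local frame, let $\phi$ be the weight of the Hodge metric and $s_0$ the function representing $s$. The functions
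$$\tfrac1m\log(e^{m\phi}+|s_0|^2)$$
are the plurisubharmonic weights of a second metric on $\mathcal L$.

On $U_0$ put $y=\log\|s\|^2$, so that $dd^cy=-m\theta$. There the curvature of the second metric is
$$\theta'=\frac{\theta}{1+e^y}+\frac{e^y}{m(1+e^y)^2}\,dy\wedge d^cy .$$
Let $\omega$ be a Kähler form in an ample class $H$. By (H2), for small rational $\delta>0$,
$$\int_{U_0}(\theta'+\delta\omega)^d\le(\mathcal L+\delta H)^d=O(\delta^{d-\nu}).$$
All terms in the expansion of the left side are nonnegative. Hence $\theta'$ has rank at most $\nu$ on $U_0$.

Since $\ker\theta'=\ker\theta\cap\ker\partial y$, it follows that $\partial y$ vanishes on $\mathcal K$. For $\xi\in\mathcal K$, the vector $\nabla_\xi s$ is a multiple of $s$. The Hodge metric on $\mathcal L^m$ is the restriction of a flat hermitian form, so $\nabla_\xi s=\partial y(\xi)\,s=0$.

*Step 2: the leaves are algebraic.* Let $\Lambda\subset U_0$ be a small connected open piece of a leaf, and let $Z$ be its Zariski closure in $U_0$. Algebraic vector fields in $\mathcal K$ preserve the ideal of functions vanishing on $\Lambda$. So $\mathcal K$ is tangent to $Z$.

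Replace $Z$ by a connected finite étale cover of its smooth locus on which the Zariski closure $\mathbf G$ of the monodromy is connected. Replace $\Lambda$ by a lift of a smaller piece; it is still Zariski dense in $Z$. Fix $z_0\in\Lambda$, and write $x=s(z_0)=w^{\otimes m}$ with $w\in\mathcal L_{z_0}$.

Let $\mathcal P\to Z$ be the bundle of isomorphisms $g\colon\mathbb V_{\mathbb C,z}\to\mathbb V_{\mathbb C,z_0}$ given by parallel transport followed by an element of $\mathbf G$. It is a flat principal $\mathbf G$-bundle with Zariski dense leaves. It is algebraic because $\nabla$ has regular singularities.

By Step 1, the horizontal lift of $\Lambda$ through the identity lies in the algebraic set
$$\mathcal Y=\{(z,g)\in\mathcal P: g(s(z))=x\}.$$
The nonempty fibres of $\mathcal Y\to Z$ have dimension $\dim\mathbf G-\dim\mathbf Gx$. So (H4) gives
$$\dim\mathbf Gx\le\dim Z-\dim\Lambda .$$

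The map $\mathcal Y\to Z$ is dominant, since its image contains $\Lambda$. Hence the local map $z\mapsto[s(z)]\in\mathbb P(\mathbb V_{\mathbb C,z_0}^{\otimes m})$ sends a neighbourhood of $z_0$ in $Z$ into the closure of the orbit $\mathbf G[x]$. Its differential has kernel $\mathcal K|_Z$, so it has rank $\dim Z-\dim\Lambda$. Therefore
$$\dim\mathbf Gx\le\dim Z-\dim\Lambda\le\dim\mathbf G[x].\tag{6}$$
In particular the stabilizers of $x$ and of $[x]$ have the same dimension. So *every element of $\mathfrak g=\operatorname{Lie}\mathbf G$ which preserves the line $\mathbb Cw$ kills $w$.*

Let $h$ be the operator on $\mathbb V_{\mathbb C,z_0}$ which multiplies the $(j,k-j)$ part by $j$. By (H3), $\operatorname{ad}h$ is a derivation of the semisimple Lie algebra $\mathfrak g$. So there is $h_0\in\mathfrak g$ such that $h-h_0$ commutes with $\mathfrak g$. In particular $h_0$ commutes with $h$. It also preserves $\mathbb W_{z_0}$, so it preserves $\mathbb W^{k,0}_{z_0}=\mathbb Cw$. Hence $h_0w=0$.

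Let $I\subset\mathbb W_{z_0}$ be the $\mathfrak g$-module generated by $w$. On $I$ we have $h-h_0=k$. So $h_0=h-k$ is diagonalizable on $I$ with eigenvalues $\le0$. Its trace on $I$ is zero, because $\mathfrak g$ is semisimple. Thus $h=k$ on $I$, which means $I=\mathbb Cw$.

So $\mathbf G[x]$ is a point, and (6) gives $\dim Z=\dim\Lambda$. The leaf is algebraic.

*Step 3: abundance.* A foliation with algebraic leaves is generically the relative tangent sheaf of a rational map with irreducible general fibre (see [Bon]). By flattening and normalizing, we get a normal projective modification $\widetilde T\to T$ and an equidimensional morphism $q\colon\widetilde T\to Q$ with connected fibres. Here $Q$ is smooth and projective of dimension $\nu$, and a general fibre is the closure of a leaf.

Let $D$ be the pull-back of $\operatorname{div}s$. It is effective and nef. By (H1) it has degree zero on a general complete intersection curve in a general fibre. So $D$ is vertical, and each of its components maps onto a divisor of $Q$.

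Let $C$ be the largest $\mathbb Q$-divisor on $Q$ with $q^*C\le D$. Then $D-q^*C$ is effective, vertical and $q$-nef, and it omits a component over each prime divisor of $Q$. Cut by general hyperplanes to obtain a surface fibred over a curve. Zariski's lemma then gives $D=q^*C$.

So $C$ is nef with $\nu(C)=\nu=\dim Q$. Hence $C$ is big and $\kappa(\mathcal L)=\nu$. ∎

### Deduction of Theorem B

Perform Steps 1–3 of §2, with $T$ dominating a model on which the moduli b-divisor descends [Am04, Theorem 0.2]. Now $T^\circ=T$ and $\Gamma=0$, and $M=N$ by the definition of the moduli divisor. Those steps use $\varphi$ only on $V$. Here $V=K$, and we take $\varphi=\mathrm{id}$.

By Lemma 2.1(1), $\mu_r$ acts on $\mathcal E$. The map $\Phi$ is the projection onto the eigensheaf containing $\sigma/\alpha$. Thus $\mathfrak a=\mathcal E\cap K'$ is that eigensheaf.

By (5), $\mathfrak a\supset\mathcal O_{T'}(\tau^*M)$. For the opposite inclusion, apply Lemma 2.1(2) and (4) to a valuation over a divisor $F\subset W$ with $a(F)=\gamma_Pm_F$. Hence
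$$\mathfrak a=\mathcal O_{T'}(\tau^*M),$$
which is Ambro's description of $M$ [Am04, §5].

The bundle $\mathcal E=p'_*\omega_{W'/T'}$ is the canonical extension of the $(k,0)$ part of the primitive middle cohomology of the fibres, where $k=\dim X-\dim S$ (see [FF14]). So Proposition 4.1 applies to $\mathcal L=\mathfrak a$. Since $\kappa$ and $\nu$ are invariant under finite pull-back, $\kappa(M)\ge0$ implies $\kappa(M)=\nu(M)$.

In that case, on a higher model $M$ is $\mathbb Q$-linearly equivalent to the pull-back of a nef and big divisor [KMM, Proposition 6-1-3]. If (F) holds, the generalized klt structure of Theorem A has $T_1=T$ and $M_1=M$. Lemma 2.2 with $H'=0$ then gives the klt pair $(S,B)$. ∎

## 5. Proof of Theorem C

We use étale cyclic covers of degree five of genus two curves. Albano and Pirola [AP] showed that their Prym map has positive-dimensional fibres. The idea is to realize, as a moduli divisor, the known failure of abundance for the tautological foliations on Hilbert modular surfaces (Brunella and McQuillan, see [Br]). Abstract variations whose Hodge line bundle is not semiample also appear in [BFMT]. The proof below does not rely on these results.

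### Step 1. Two independent periods

Let $C$ be a smooth curve of genus two, and let $\eta\in\operatorname{Pic}^0C$ have order five. By Riemann–Roch, $H^0(K_C+j\eta)$ is one-dimensional for $j=1,\dots,4$. Let $\omega_j$ be a generator and $D_j$ its divisor.

**Lemma 5.1.** *The quadratic differentials $\omega_1\omega_4$ and $\omega_2\omega_3$ are linearly independent.*

*Proof.* The hyperelliptic involution $\iota$ acts by $-1$ on $\operatorname{Pic}^0C$, so $D_4=\iota D_1$ and $D_3=\iota D_2$. Suppose $D_1+D_4=D_2+D_3$, and write $D_1=x+y$.

Then $D_2\le x+y+\iota x+\iota y$. Moreover $D_2$ is not linearly equivalent to $D_1$, $D_4$ or $K_C$. So, after possibly exchanging $x$ and $y$, we have $D_2=x+\iota y$.

Now $2K_C+3\eta\sim D_1+D_2\sim K_C+2x$, which gives $D_3=2x$. But also $D_3=\iota D_2=\iota x+y$. Hence $y=x=\iota x$ and $D_1\sim K_C$, a contradiction. ∎

The class $\eta$ defines an étale $\mu_5$-cover $\widetilde C\to C$ of genus six. Take a family of such covers over a smooth threefold $\mathcal R$ which is étale over the moduli stack of genus two curves.

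Let $\mathbb V$ be the variation with fibres $H^1(\widetilde C,\mathbb Z)$. It decomposes into eigenspaces
$$\mathbb V_{\mathbb C}=\bigoplus_{j=0}^4\mathbb V_j,\qquad \mathbb V_j^{1,0}=H^0(K_C+j\eta).$$
For $j\ne0$, the local system $\mathbb V_j$ has rank two and Hodge numbers $(1,1)$. These four local systems are defined over $\mathbb Q(\zeta_5)$ and are Galois conjugate.

The position of $\mathbb V_j^{1,0}$ in $\mathbb V_j$ gives a multivalued holomorphic period $z_j$ with values in a disc. For a Kodaira–Spencer class $\xi\in H^1(C,T_C)$, we have $dz_j(\xi)=0$ exactly when $\xi\cdot\omega_j=0$ in $H^1(C,j\eta)$. By Serre duality this means $\langle\xi,\omega_j\omega_{5-j}\rangle=0$. So Lemma 5.1 gives $dz_1\wedge dz_2\ne0$ on $\mathcal R$.

### Step 2. A Hodge line bundle with no sections

Choose an irreducible surface in $\mathcal R$ on which $dz_1\wedge dz_2$ is not identically zero. By stable reduction [dJ], after a generically finite base change the curves $\widetilde C$ extend to a family of stable curves
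$$\pi\colon W\to S .$$
Here $S$ is a smooth projective surface, and $\pi$ is the pulled-back smooth family over the complement $U$ of an snc divisor.

The action of $\mu_5$ extends to $W$, because $\operatorname{Aut}_S(W)$ is finite over the normal variety $S$. At a node of a fibre, $W$ has a local analytic equation $xy=t_1^at_2^b$. These are Gorenstein toric singularities, so $W$ is normal and klt.

The local monodromies are unipotent, and $\pi_*\omega_{W/S}$ is the canonical extension of $\mathbb V^{1,0}$. Let $\mathcal L\subset\pi_*\omega_{W/S}$ be the eigensheaf extending $\mathbb V_1^{1,0}$. It is a line bundle.

**Lemma 5.2.** $\kappa(S,\mathcal L)=-\infty$.

*Proof.* Otherwise, by Proposition 4.1, the general leaves of the foliation $dz_1=0$ are algebraic. So there is a smooth algebraic curve $Z\subset U$ on which $z_1$ is locally constant and $z_2$ is not.

On $Z$, the line $\mathbb V_1^{1,0}$ and its orthogonal complement are flat. Hence $\mathbb V_1|_Z$ has abelian monodromy, and so does its Galois conjugate $\mathbb V_2|_Z$. By the semisimplicity in (H3), the monodromy of $\mathbb V_2|_Z$ is then finite.

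So $z_2$ is a single-valued bounded holomorphic function on a finite étale cover of $Z$. Such a function on an algebraic curve is constant, a contradiction. ∎

### Step 3. The sub-pair

Let $D\ge0$ be the zero divisor of the evaluation map $\pi^*\mathcal L\to\omega_{W/S}$. It is a $\mu_5$-invariant Cartier divisor. Put
$$q\colon W\to X=W/\mu_5,\qquad f\colon X\to S,\qquad A=K_S+\mathcal L .$$
Define $\Delta$ by
$$q^*(K_X+\Delta)=K_W-D .$$
A general fibre of $(X,\Delta)$ is $(C,-D_1)$.

The sub-pair $(W,-D)$ is sub-klt, so $(X,\Delta)$ is sub-klt by the Hurwitz formula. We have $K_W-D\sim\pi^*A$, and taking norms gives $K_X+\Delta\sim_{\mathbb Q}f^*A$.

We check (F). Work over an open set of $S$ on which $\mathcal L$ has a generator $\omega$. Let $u\in\mathbb C(X)$ be a section of $\mathcal O_X(\lceil-\Delta\rceil)$ over this set. Then $\operatorname{ord}_Fu+a(F)>0$ for all prime divisors $F\subset X$ over it. By the Hurwitz formula,
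$$\operatorname{ord}_{F'}u+1+\operatorname{mult}_{F'}D>0$$
for all prime divisors $F'\subset W$ over it. So $u\omega$ is a regular section of $\omega_{W/S}$. Since $u$ is $\mu_5$-invariant, $u\omega$ lies in the eigensheaf $\mathcal L=\mathcal O_S\,\omega$. Hence $u\in\mathcal O_S$, which proves (F).

By Lemma 5.2, $\kappa(S,A-K_S)=-\infty$. Since $f_*\mathcal O_X=\mathcal O_S$, no effective $B$ satisfies $K_X+\Delta\sim_{\mathbb Q}f^*(K_S+B)$. By Theorem B it follows that $\kappa(M)=-\infty$.

Condition (F) persists on a log resolution of $(X,\Delta)$ [Fu99, Claim (A)]. That resolution is a basic slc-trivial fibration in the sense of [Fu22] whose moduli part is not b-semiample.

Finally, let $n>d\ge2$ and let $J$ be an elliptic curve. The morphism $X\times J^{n-3}\to S\times J^{d-2}$, with the pulled-back divisors, has the same properties in dimensions $(n,d)$. ∎

## References

* [AP] A. Albano, G. P. Pirola, *Dihedral monodromy and Xiao fibrations*, Ann. Mat. Pura Appl. 195 (2016).
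* [Am04] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).
* [Am05] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. 141 (2005).
* [An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compos. Math. 82 (1992).
* [BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture*, arXiv:2508.19215.
* [BZ] C. Birkar, D.-Q. Zhang, *Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs*, Publ. Math. IHÉS 123 (2016).
* [BCFN] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo, *A differential approach to Ax–Schanuel, I*, arXiv:2102.03384.
* [Bon] P. Bonnet, *Minimal invariant varieties and first integrals for algebraic foliations*, Bull. Braz. Math. Soc. 37 (2006).
* [Bou] S. Boucksom, *On the volume of a line bundle*, Internat. J. Math. 13 (2002).
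* [BGLM] L. Braun, D. Greb, K. Langlois, J. Moraga, *Reductive quotients of klt singularities*, Invent. Math. 237 (2024).
* [Br] M. Brunella, *Birational Geometry of Foliations*, Springer, 2015.
* [CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).
* [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
* [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
* [Fu99] O. Fujino, *Applications of Kawamata's positivity theorem*, Proc. Japan Acad. Ser. A 75 (1999).
* [Fu22] O. Fujino, *Fundamental properties of basic slc-trivial fibrations I*, Publ. RIMS 58 (2022); arXiv:1804.11134.
* [FF14] O. Fujino, T. Fujisawa, *Variations of mixed Hodge structure and semipositivity theorems*, Publ. RIMS 50 (2014).
* [FF19] O. Fujino, T. Fujisawa, *On semipositivity theorems*, Math. Res. Lett. 26 (2019).
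* [FFL] O. Fujino, T. Fujisawa, H. Liu, *Fundamental properties of basic slc-trivial fibrations II*, Publ. RIMS 58 (2022).
* [FG12] O. Fujino, Y. Gongyo, *On canonical bundle formulae and subadjunctions*, Michigan Math. J. 61 (2012).
* [FG14] O. Fujino, Y. Gongyo, *On the moduli b-divisors of lc-trivial fibrations*, Ann. Inst. Fourier 64 (2014).
* [GM] C. Godfrey, T. Murayama, *Pure subrings of Du Bois singularities are Du Bois singularities*, arXiv:2208.14429.
* [HLS] Z. Hu, K. Liu, Y. Shen, *Semiampleness of Hodge line bundles and b-semiampleness of the moduli part*, arXiv:2611.12744.
* [KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987).
* [Ko] J. Kollár, *Subadditivity of the Kodaira dimension: fibers of general type*, Adv. Stud. Pure Math. 10 (1987).
* [Sc] H. Schoutens, *Log-terminal singularities and vanishing theorems*, arXiv:math/0303189.
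* [TY] S. Takagi, T. Yamaguchi, *On the behavior of adjoint ideals under pure morphisms*, arXiv:2312.17537.
* [Ya] T. Yamaguchi, *F-pure and F-injective singularities in equal characteristic zero*, arXiv:2312.14508.
* [Zh] Z. Zhuang, *Direct summands of klt singularities*, Invent. Math. 237 (2024).
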